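# An algebraic Pontryagin–Thom theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that algebraic cobordism $\mathrm{MGL}^{*,*}$ is computed in every bidegree by a simplicial space of projective quasi-smooth derived schemes. No relations, group completion or sheafification are imposed. The result is integral in characteristic zero, and holds over every perfect field after inverting the characteristic. It extends Levine's comparison theorem to all bidegrees and to positive characteristic.

## 1. Introduction

Let $k$ be a perfect field of exponential characteristic $e$, so $e=1$ in characteristic zero. Unless stated otherwise, schemes and derived schemes are quasi-projective over $k$, and fibre products and zero loci $V(\cdots)$ are derived.

Let $\mathrm{Sm}$ be the category of smooth schemes. Let $\mathcal Q$ be the ∞-category of quasi-smooth derived schemes, those that are locally the zero locus of finitely many functions on a smooth scheme. Its classical objects are the local complete intersections (lci).

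For a derived scheme $X$, let $\mathcal Z_d(X)$ be the ∞-groupoid of projective morphisms $Z\to X$ with $Z\in\mathcal Q$ of virtual dimension $d$. Using the algebraic simplices $\Delta^q$, put
$$B_d(X)=\big|\,[q]\mapsto \mathcal Z_{d+q}(X\times\Delta^q)\,\big|.$$
For a closed subset $F\subset X$, define $B_d(X\text{ on }F)$ in the same way, using the cycles that lie set-theoretically over $F$.

Write $\mathrm{MGL}'$ for Borel–Moore homology [D]. Thus $\mathrm{MGL}'_{a,b}(X)=\mathrm{MGL}_X^{2m-a,m-b}(M)$ when $X$ is closed in a smooth $M$ of dimension $m$.

**Theorem A.**

1. Let $M$ be smooth of pure dimension $m$ and let $F\subset M$ be closed. For every $n\in\mathbb Z$ there is a natural equivalence of infinite loop spaces
$$B_{m-n}(M\text{ on }F)[1/e]\simeq \mathrm{Map}_{\mathrm{SH}(k)}\big(\Sigma^\infty M/(M\setminus F),\,\Sigma^{2n,n}\mathrm{MGL}\big)[1/e].$$
Thus the $i$-th homotopy group of the left side is $\mathrm{MGL}^{2n-i,n}_F(M)[1/e]$.
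2. For $X\in\mathcal Q$ and all $i\ge0$, we have $\pi_iB_d(X)[1/e]\cong \mathrm{MGL}'_{2d+i,d}(X)[1/e]$.
3. For arbitrary $X$, we have $\pi_0B_d(X)[1/e]\cong \mathrm{MGL}'_{2d,d}(X)[1/e]$.

These isomorphisms commute with projective pushforward and preserve fundamental classes of smooth schemes.

Since $\mathrm{MGL}_F^{a,b}(M)=0$ for $a>2b$, part (1) describes all the groups $\mathrm{MGL}'_{*,*}[1/e]$ of every quasi-projective scheme. Its proof includes an analogue of Bloch's localization theorem.

**Theorem B.** For every closed immersion $Y\to X$ between objects of $\mathcal Q$, the sequence $B_d(Y)\to B_d(X)\to B_d(X\setminus Y)$ is a fibre sequence of spectra after inverting $e$.

Let $\Omega_*$ be derived algebraic bordism as defined in [A]. In characteristic zero it is the theory of Levine and Morel [LM].

**Corollary C.**

1. For every $X$, we have $\Omega_d(X)[1/e]\cong\mathrm{MGL}'_{2d,d}(X)[1/e]$. In particular, $\Omega_*[1/e]$ has the right exact localization sequence, and $\Omega_*(k)[1/e]=\mathbb L[1/e]$, where $\mathbb L$ is the Lazard ring.
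2. In characteristic zero, two smooth projective $d$-dimensional varieties have the same Chern numbers if and only if they are joined by a finite chain of projective quasi-smooth derived families over $\mathbb A^1$.

### Previous results

- Levine [L] proved $\Omega_d(X)\cong\mathrm{MGL}'_{2d,d}(X)$ in characteristic zero. Levine–Pandharipande [LP] and Lowrey–Schürg [LS] gave other presentations of these groups. The problem of finding a cycle model for all of $\mathrm{MGL}^{*,*}$ is recorded in [LD].
- Elmanto, Hoyois, Khan, Sosnilo and Yakerson [EHKSY] described $\Omega^\infty\Sigma^{2n,n}\mathrm{MGL}$ by finite quasi-smooth schemes. Their description requires $n\geq0$ and sheafification. In §§1.4–1.5 they ask for a global description for all $n\in\mathbb Z$. Theorem A gives one, with $e$ inverted.
- In positive characteristic, Annala [A] proved that $\Omega_*[1/e]$ is homotopy invariant and generated by smooth varieties. He computed $\Omega_d(k)[1/e]$ for $d\le2$, and left the higher dimensions and the localization sequence as conjectures.
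- On the homotopy-theoretic side, the Hopkins–Morel isomorphism was proved by Hoyois [H] after inverting $e$, and recently at the characteristic by Bachmann–Hopkins [BH].

We do not treat the $p$-primary part in characteristic $p$. In Theorems A(1), A(2) and B, we invert $e$ only because the alterations in (I) below need not be birational. Those theorems use neither weak factorization nor the Hopkins–Morel isomorphism.

### Cited results and method

Besides standard derived geometry and the formal properties of $\mathrm{MGL}$, we use three results.

**(I)** [T, Theorem 1.2.5] Every integral variety has a projective separable alteration with smooth source and degree a power of $e$. The preimage of a given nowhere dense closed subset can be made a strict normal crossing divisor. We call such alterations *good*.

**(II)** [EHKSY, §3.4], [HJNTY, §6] Let $\mathcal F^n$ be the presheaf on $\mathrm{Sm}$ of finite quasi-smooth morphisms of virtual codimension $n$. For $n\ge1$ there are equivalences $L_{\rm mot}\mathcal F^n\simeq\Omega^\infty\Sigma^{2n,n}\mathrm{MGL}$, compatible with sums and products. The zero section of a vector bundle represents its Thom class.

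**(III)** [H] For every finitely generated field $K/k$, we have $\mathrm{MGL}_{2*,*}(K)[1/e]=\mathbb L[1/e]$. This is used only in §8.

The main task is to prove descent for $B[1/e]$. We show that a cycle extends across a divisor after multiplication by the class of an alteration, and that this class is invertible. For extendable cycles, descent reduces to one relation coming from a pencil of conics. The use of alterations of projective space is inspired by [A]. Section 2 proves, from $\mathbb A^1$-families alone, relations that are imposed or deduced from imposed relations in [LP] and [AY].

## 2. Relations among cycles

For a presheaf $G$, write $\mathrm{Sing}\,G(T)=|G(T\times\Delta^\bullet)|$. This is its universal $\mathbb A^1$-invariant localization.

Let $\mathcal P^n(X)$ be the ∞-groupoid of projective quasi-smooth morphisms to $X$ of virtual codimension $n$. We call these *operators*. Put $A^n(X)=\pi_0\mathrm{Sing}\,\mathcal P^n(X)$. For any $Y\to X$, possibly non-separated, define $A^n(X;Y)$ similarly, using operators equipped with a lift to $Y$.

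Disjoint union and fibre product make $A^*(X)$ a graded semiring, which acts on $\pi_*B_*(X)$. The spaces $B_*(X)$ have projective pushforwards and quasi-smooth pullbacks, and are $\mathbb A^1$-invariant. Base change and projection formulas hold at the level of cycles. Any map from an object of $\mathcal Q$ to a smooth scheme is quasi-smooth, so
$$\mathrm{Sing}\,\mathcal P^n(X)=B_{\dim X-n}(X)\qquad(X\in \mathrm{Sm}).$$
We often omit dimension indices. We write $p$ for a projection when its meaning is clear.

The zero locus of a section of a vector bundle $V$ defines a class $\mathrm{eu}(V)\in A^*(X)$. It is independent of the section by linear homotopy, and $\mathrm{eu}(\mathcal O)=0$. For an exact sequence $0\to V'\xrightarrow{\iota}V\to V''\to0$, the bundle
$$\mathrm{coker}\big((\iota,t):V'\to V\oplus V'\big)\tag{1}$$
on $X\times\mathbb A^1$ deforms $V$ to $V'\oplus V''$.

**Lemma 2.1.**

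(a) The element $1\in A^0(k)$ has an additive inverse. Hence $A^*(X)$ is a ring, and $B_d(X)$ is grouplike and defines a connective spectrum.

(b) For smooth $X$, the class $\mathrm{eu}(V)$ depends only on $[V]\in K_0(X)$.

*Proof.* (a) For a rank two bundle $V$ on $\mathbb P^1$, let $c(V)\in A^0(k)$ be the pushforward of $\mathrm{eu}(\mathcal O(1)\oplus T_{\mathbb P(V)/\mathbb P^1})$. Here $\mathbb P(V)$ parametrizes rank one quotients. If $V=\mathcal L_1\oplus\mathcal L_2$, a vertical vector field vanishes simply on the two coordinate sections. So $c(V)=p_*\mathrm{eu}(\mathcal L_1)+p_*\mathrm{eu}(\mathcal L_2)$. Deforming $\mathcal O^2$ to $\mathcal O(1)\oplus\mathcal O(-1)$ gives $0=1+p_*\mathrm{eu}(\mathcal O(-1))$.

(b) By (1), the group completion of the monoid of $\mathbb A^1$-deformation classes of bundles receives a map from $K_0$. So if $[V]=[V_1]$, then $V\oplus V'$ and $V_1\oplus V'$ are joined by a chain of deformations for some $V'$. In the projective completion of $V'$, the zero section is cut out by a section of $V'(1)$, and $\mathcal O(1)$ is trivial on it. Therefore $\mathrm{eu}(V)=p_*\mathrm{eu}((V\oplus V')(1))$, and likewise for $V_1$. ∎

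**Lemma 2.2.** Let $P\to X$ be the projective completion of a line bundle, with sections $0$ and $\infty$. In $A^1(P\times_XP)$,
$$[\Delta]+[P\to(\infty,0)]=[\infty\times P]+[P\times 0],\tag{2}$$
where the second term is the fibrewise constant map. Consequently $0_*$ identifies $B(X)$ with the fibre of $\infty^*:B(P)\to B(X)$, with inverse $p_*$.

*Proof.* By pullback we may assume $X=\mathbb P^a\times\mathbb P^b$ with $a,b\ge2$. In the triple fibre power $P^3$, with projections $z_i$, consider
$$\Gamma=\{z_1=z_2,\ z_3=\infty\}\sqcup\{z_1=\infty,\ z_2=0\}.$$
Let $\Gamma'$ be its image under the exchange of $z_1$ and $z_3$. Under $(z_1,z_2)$, these cycles push forward to the two sides of (2).

Let $N_\infty$ be the normal bundle of the section $\infty$, and put $\mathcal L=z_2^*T_{P/X}\otimes N_\infty$. On both $\Gamma$ and $\Gamma'$, this restricts to the determinant of the normal bundle. Moreover
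$$H^2(P^3,\mathcal L^{-1})=H^1(X,N_\infty^{-1})=0.$$
The Serre construction therefore gives a rank two bundle $0\to\mathcal O\to V\to I_\Gamma\otimes\mathcal L\to0$ with $\mathrm{eu}(V)=[\Gamma]$. It gives a similar bundle $V'$ for $\Gamma'$.

Let $\alpha_1,\beta,\alpha_3\in K_0(P^3)$ be the classes of the structure sheaves of $\{z_1=\infty\}$, $\{z_2=0\}$ and $\{z_3=\infty\}$. The divisor $\{z_1=z_2\}$ is linearly equivalent to the sum of the first two, so
$$[\mathcal O_\Gamma]=(\alpha_1+\beta-\alpha_1\beta)\alpha_3+\alpha_1\beta.$$
This is symmetric in $\alpha_1,\alpha_3$. Thus $[V]=[V']$, and Lemma 2.1(b) proves (2).

Applying (2) as a correspondence shows that $\alpha=0_*p_*\alpha$ for every $\alpha\in\pi_*B(P)$ with $\infty^*\alpha=0$. The last assertion follows, since $p_*0_*$ and $\infty^*p^*$ are identities. ∎

**Lemma 2.3 (double points).** Let $D_1=V(a)$ and $D_2=V(b)$ be zero loci of sections of line bundles on $W$, and put $D=V(ab)$. Let $P\to W$ be a $\mathbb P^1$-bundle with homogeneous coordinates $x,y$ such that $x$ and $by$ are sections of the same line bundle. In $A^1(W;D)$,
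$$[D]=[D_1]+[V(ax,b)]-[V(a,b)],$$
where the last two zero loci are taken in $P$. Both are quasi-smooth over $D_2$. If $\mathcal O(D)$ is trivial, then $[V(ax,b)]=[D_2]$.

*Proof.* By pullback, assume that $W$ is the total space of a sum of two line bundles over a product of projective spaces, with $a,b$ tautological.

Put $0=V(y)$ and $\infty=V(x)$. Blow up $(0,\infty)=V(y_1,x_2)$ in $P\times_WP$. Let $V(c_1)$ and $V(c_2)$ be the strict transforms of $V(y_1)$ and $V(x_2)$. They are disjoint, so $ab$ vanishes on the classical complete intersection $\Gamma=V(ac_2,bc_1)$.

Pull (2) back to $\Gamma$ and push it forward to $A^1(W;D)$. The four cycles in (2) avoid the centre of the blow-up, so we obtain
$$[V(ax,by)]+[V(a,b)]=[V(ax,b)]+[V(a,by)].$$
The families $V(ax,by-tx)$ and $V(a,by-tx)$ map to $D$. They give $[V(ax,by)]=[D]$ and $[V(a,by)]=[D_1]$. If $\mathcal O(D)$ is trivial, use also $V(ax-ty,b)$. ∎

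**Lemma 2.4.** The class of a good alteration $Y\to\mathbb P^N$ is a unit in $A^0(\mathbb P^N)[1/e]$.

*Proof.* Suppose $\kappa$ assigns a class $\kappa(\mathcal L)\in A^*(S)$ to every $S\in\mathrm{Sm}$ with a map to $\mathbb P^N$ and a line bundle $\mathcal L$, compatibly with pullback. On the projective completion of $\mathcal L$, let $\mathcal H$ be the line bundle of the zero section. The class $\kappa(\mathcal H)-\kappa(\mathcal O)$ vanishes on $\infty$. By Lemma 2.2 it equals $0_*\kappa'(\mathcal L)$, where $\kappa'(\mathcal L)$ is its pushforward to $S$. Restricting to the zero section gives
$$\kappa(\mathcal L)=\kappa(\mathcal O)+\mathrm{eu}(\mathcal L)\,\kappa'(\mathcal L).$$
The assignment $\kappa'$ is again compatible with pullback, so we can iterate.

The diagonal of $\mathbb P^N$ has class $\mathrm{eu}(Q\boxtimes\mathcal O(1))$, with $Q$ the universal rank $N$ quotient. Take $\kappa(\mathcal L)=\mathrm{eu}(Q\otimes\mathcal L)$. Since $h=\mathrm{eu}(\mathcal O(1))$ satisfies $h^{N+1}=0$, iteration gives $[\Delta]=\sum_j \alpha_j\boxtimes h^j$. Applying this correspondence to $[Y]$ yields $[Y]=\sum_j a_jh^j$ with $a_j\in A^*(k)$. It remains to show that $a_0$ is a unit.

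A finite étale $k$-scheme of degree $r$ has class $r$. Indeed, each component is defined by a monic polynomial in one variable, all monic polynomials of a given degree $s$ are linearly homotopic, and we can induct using $t^{s-1}(t-1)$.

Choose a closed point $x$, of degree a power of $e$, over which $Y$ is finite étale. This is possible also for finite $k$, since the union of its extensions of $e$-power degree is infinite. Restricting to $x$ and pushing forward gives $\deg(x)a_0=\deg(x)\deg(Y/\mathbb P^N)$. ∎

Let $\widetilde{\mathbb P}\to\mathbb P^1$ be the projective line with both $0$ and $\infty$ doubled. For $i,j\in\{0,1\}$, let $s_{ij}$ be the section through the $i$-th copy of $0$ and the $j$-th copy of $\infty$.

**Lemma 2.5 (cut and paste).** In $A^0(\mathbb P^1;\widetilde{\mathbb P})$ we have $s_{00}+s_{11}=s_{01}+s_{10}$.

*Proof.* Take rational points $a_0,a_1,b_0,b_1\in\mathbb P^2$, no three collinear. Let $\ell_a,\ell_b$ be equations of the lines $a_0a_1$ and $b_0b_1$. Let $W\to\mathbb A^1$ be the pencil of conics through the four points, with the member $\ell_a\ell_b=0$ removed.

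The ratio $\ell_a/\ell_b$ is a morphism $W\to\mathbb P^1$. Its fibre over $0$ consists of the two disjoint sections $a_i$, and its fibre over $\infty$ of the two sections $b_j$. This labelling lifts it to $\widetilde{\mathbb P}$, and the line $a_ib_j$ becomes $s_{ij}$.

The two singular fibres of $W$ have the same class. By Lemma 2.3 these classes are $s_{00}+s_{11}-\nu$ and $s_{01}+s_{10}-\nu'$. Here $\nu,\nu'$ are constant maps from $\mathbb P^1$ to rational points of $\mathbb G_m$. Those points lie on an affine line in $\widetilde{\mathbb P}$, so $\nu=\nu'$. ∎

## 3. Moving cycles by operators

The next lemma lets us move each cycle by a different operator, without making compatible choices.

**Lemma 3.1.** Let $r\ge1$. Let $\Phi$ be a presheaf of spaces on $\mathrm{Sm}$. Let $G'\subset G$ be presheaves of $E_\infty$-monoids, with each $G'(T)$ a union of components of $G(T)$. Suppose given, functorially in $T$ and $\theta\in\Phi(T)$, a simplicial $E_\infty$-semiring $R_\bullet(\theta)$ and an additive simplicial map
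$$R_\bullet(\theta)\to G(T\times\Delta^\bullet),\qquad u\mapsto u\theta.$$
Assume that, for every $\theta$:

- $\pi_0|R(\theta)|$ is a ring;
- the preimage $I_\bullet(\theta)$ of $G'$ is an ideal;
- some $u\in I_0(\theta)$ is invertible in $\pi_0|R(\theta)|[1/r]$.

Then the map $\mathrm{Sing}\,\Phi\to(\mathrm{Sing}\,G)[1/r]$ induced by $\theta\mapsto1\theta$ lifts to $(\mathrm{Sing}\,G')[1/r]$. On the subpresheaf where $1\theta\in G'$, the lift is the evident one.

*Proof.* Both $|I(\theta)|$ and $|R(\theta)|$ are modules over $|R(\theta)|$. So multiplication by $u$ is an equivalence on each after inverting $r$. It also maps $R_\bullet(\theta)$ into $I_\bullet(\theta)$. Hence the natural map $|I(\theta)|[1/r]\to|R(\theta)|[1/r]$ is an equivalence.

The unit of $R(\theta)$ thus gives a point of $|I(\theta)|[1/r]$, natural in $(T,\theta)$. Its image in $(\mathrm{Sing}\,G')(T)[1/r]$ defines a map of presheaves out of $\Phi$. This extends to $\mathrm{Sing}\,\Phi$ because the target is $\mathbb A^1$-invariant. If $1\theta\in G'$, then $I(\theta)=R(\theta)$, which gives the last assertion. ∎

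Let $\mathcal F^n_N(T)=\mathcal F^{n+N}(\mathbb P^N\times T)$, and let $\mathcal F^n_\infty$ be the colimit along linear inclusions. Forgetting the map to $\mathbb P^N$ defines $\mathcal F^n_\infty\to\mathcal P^n$.

**Proposition 3.2.** The map $\mathrm{Sing}\,\mathcal F^n_\infty\to\mathrm{Sing}\,\mathcal P^n$ of presheaves of $E_\infty$-monoids on $\mathrm{Sm}$ has a section $\sigma$. Its restriction to $\mathcal F^n=\mathcal F^n_0$ is homotopic to the natural map.

*Proof.* Let $G(T)$ classify pairs $(Z,\mathcal L)$, with $Z\in\mathcal P^n(T)$ and $\mathcal L$ a globally generated line bundle. Let $G'$ consist of the pairs where $\mathcal L$ is ample over $T$.

The fibre of $\mathcal F^n_\infty\to G'$ over $(Z,\mathcal L)$ is the presheaf of finitely supported sequences $s$ of sections generating $\mathcal L$. Fix one such sequence $s^*$, of length $l$, and let $\mathrm{sh}$ be the shift by $l$ places. The homotopies $(1-t)s+t\,\mathrm{sh}(s)$ and $(1-t)\,\mathrm{sh}(s)+ts^*$ contract this fibre. So $\mathrm{Sing}\,\mathcal F^n_\infty\simeq\mathrm{Sing}\,G'$.

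Apply Lemma 3.1 with $r=1$ and $\Phi=\mathcal P^n$. Let $R_q(Z)$ classify pairs $(Z',\mathcal L)$, with $Z'\in\mathcal P^0(Z\times\Delta^q)$ and $\mathcal L$ globally generated and ample over $Z\times\Delta^q$. Multiplication is given by fibre product and tensor product. The pairs with $\mathcal L$ ample over $T\times\Delta^q$ form an ideal.

The families in Lemma 2.1(a) carry compatible very ample bundles, obtained from the total space of the deformation of $\mathbb P(V)$. So $\pi_0|R(Z)|$ is a ring. For an immersion $Z\to\mathbb P^N$, the element $x=(Z,\mathcal O(1))$ lies in the ideal. We show that it is a unit, using a form of the Becker–Gottlieb transfer.

For a globally generated bundle $V$, let $\tau(V)$ be the zero locus of a relative vector field on $\mathbb P(V)$, equipped with $\mathcal O(1)$. On $\mathbb P(V'\oplus V'')$, use the vector field of the projector onto $V'$. It vanishes set-theoretically on $\mathbb P(V')\sqcup\mathbb P(V'')$. The complement of $\mathbb P(V'')$ is a vector bundle over $\mathbb P(V')$. There the field is, up to sign, the tautological section of the vertical subbundle of the tangent bundle. Deform the tangent bundle to the split extension, keeping this section of the subbundle. This deforms that component of the zero locus to $\tau(V')$. Hence $\tau(V'\oplus V'')=\tau(V')+\tau(V'')$.

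By (1), $\tau$ is additive on exact sequences of globally generated bundles. Applying it to the Koszul sequences
$$0\to\Lambda^{j-1}T_{\mathbb P^N}\to\mathcal O(j)^{\oplus\binom{N+1}j}\to\Lambda^jT_{\mathbb P^N}\to0$$
gives $(1-x)^{N+1}=0$. So $x$ is a unit.

Finally, $R(\coprod Z_i)=\prod R(Z_i)$, compatibly with the units and ideals. The construction is therefore natural on the Γ-spaces of tuples $(Z_i)$, and so gives an $E_\infty$-map. ∎

## 4. Extending cycles

The next proof combines deformation to the normal bundle (see [HKR]) with the substitution $t\mapsto f^m$ familiar from Quillen's patching argument.

**Lemma 4.1.** Let $C_0\to C$ be a morphism in $\mathcal Q$ and let $f$ be a function on $C$. Let $\bar D$ be a classical equidimensional lci scheme, with a map $\bar D\to C_0$ whose composite to $C$ is a closed immersion. Let $\bar Q$ be a vector bundle of constant rank on $\bar D$. Write $D$ and $Q$ for the restrictions to $f\ne0$.

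Suppose $Z\to C_0[1/f]$ has classical truncation $D$, and $\pi_*\mathcal O_Z=\Lambda^*Q$ as a graded algebra. Then $Z$ is the restriction to $f\neq0$ of a $C_0$-scheme $\bar Z$ that is closed in $C$ and quasi-smooth over $k$, of virtual dimension $\dim\bar D-\operatorname{rk}\bar Q$.

*Proof.* First, $Z$ splits over every affine open of $D$. The obstructions to lifting the identity of $\mathcal O_D$ up the Postnikov tower of the $k[f]$-algebra $\mathcal O_Z$ lie in $\mathrm{Ext}^{i+1}(L_{D/k[f]},\Lambda^iQ)$ for $i\ge1$. They vanish because the cotangent complex has projective amplitude $[0,1]$. Since $Q$ is projective, we then obtain $\mathrm{Sym}_{\mathcal O_D}(Q[1])\simeq\mathcal O_Z$ over $k[f]$ on this open.

For $T$ over $\mathbb A^1=\operatorname{Spec}k[t]$, with zero fibre $T_0$, put
$$\mathcal D(T)=Z(T)\times_{Z(T_0)}D(T_0).$$
This defines $\mathcal D\to Z\times\mathbb A^1$, an isomorphism over $t\neq0$. Since $L_{D/Z}=Q[2]$, its zero fibre is
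$$N=\operatorname{Spec}_D\mathrm{Sym}(Q[1]),$$
which maps to $Z$ through $D$. Where $Z$ splits, the fibre sequence $\mathcal O_T\xrightarrow{t}\mathcal O_T\to\mathcal O_{T_0}$ identifies $\mathcal D$ with $N\times\mathbb A^1$ over $k[f,t]$. In particular $\mathcal D$ is a derived scheme, affine over $C_0$.

Put $\bar N=\operatorname{Spec}_{\bar D}\mathrm{Sym}(\bar Q[1])$. Let $\mathcal D_\infty$ be the relative spectrum over $C_0$ of $\mathcal O_{\bar N}\times_{\mathcal O_N}\mathcal O_{\mathcal D}$. It is defined over the ring
$$S=k[f]\oplus t\,k[f^{\pm1},t]=\bigcup_m S_m,\qquad S_m=k[f,t/f^m].$$
Over affine opens of $\bar D$, the splittings identify $\mathcal D_\infty$ with $\bar N\otimes_{k[f]}S$. Thus $\mathcal D_\infty$ is finitely presented and quasi-smooth over $S$, of constant relative virtual dimension. Its map to $C\otimes_{k[f]}S$ is a closed immersion, as one sees on classical truncations.

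By finite presentation, $\mathcal D_\infty\to C_0\otimes_{k[f]} S$ descends, with these properties, to some $\mathcal D_m\to C_0\otimes_{k[f]} S_m$. Since $S_m[1/f]=S[1/f]$, we have $\mathcal D_m[1/f]=\mathcal D$. Let $\bar Z$ be the base change of $\mathcal D_m$ along $S_m\to k[f]$, $t\mapsto f^m$. Where $f$ is invertible so is $t$, and $\bar Z$ restricts to $Z$. ∎

**Proposition 4.2.** Let $C_0\to C$ be a projective morphism in $\mathcal Q$ and let $g:C\to\mathbb P^1$ be a morphism. Write $C^\circ=g^{-1}(\mathbb G_m)$. Let $Z\in\mathcal Q$ have pure virtual dimension, and let $Z\to C_0$ induce a closed immersion $Z\to C^\circ$.

There is an operator $C'\in\mathcal P^0(C)$, invertible in $A^0(C)[1/e]$, with the following property. The map $Z\times_CC'\to C_0\times_CC'$ is the restriction over $\mathbb G_m$ of a map $\bar Z\to C_0\times_CC'$, where $\bar Z\in\mathcal Q$ has the same virtual dimension as $Z$ and is closed in $C'$.

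*Proof.* Embed $C$ as a nowhere dense closed subscheme of an open $M\subset\mathbb P^N$. The immersion $Z\to\mathbb P^N$ is quasi-smooth, with a conormal bundle $\mathcal N$. In the next two paragraphs, closures and inverse images are classical and scheme-theoretic.

Let $Y_1$ be the blow-up of $\mathbb P^N$ along the closure of $Z_{\rm cl}$, and let $D_1$ be the inverse image of $Z_{\rm cl}$. Let $Q_1$ be the kernel of the surjection $\mathcal N|_{D_1}\to\mathcal O(-D_1)|_{D_1}$. After twisting by a line bundle from $Y_1$, it is globally generated. This gives a map $D_1\to\mathrm{Gr}\times(C_0)_{\rm cl}$, where $\mathrm{Gr}$ is a Grassmannian. The target is projective over $M$. So the map extends to the closure of $D_1$ in $Y_1|_M$ after a blow-up with centre disjoint from $D_1$ [St, Tag 081T].

Blow up $Y_1$ along the closure of that centre, and take a good alteration $Y$ of the result. Let $D$ be the inverse image of $D_1$, and let $\bar D$ be its closure in $Y|_M$. Since $Y$ is smooth, $\bar D$ is a Cartier divisor. By construction, the map $D\to C_0$ and the pullback $Q$ of $Q_1$ both extend to $\bar D$.

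Put $C'=C\times_{\mathbb P^N}Y$. Its class is a unit by Lemma 2.4. The local equations of $Z'=Z\times_{\mathbb P^N}Y$ generate the invertible ideal of $D$. After a linear change they are $(\delta,0,\dots,0)$, with $\delta$ an equation of $D$. Hence $\pi_*\mathcal O_{Z'}=\Lambda^*Q$. Apply Lemma 4.1 over the two standard charts of $\mathbb P^1$ and glue. ∎

## 5. Descent

Write $\mathbf B(X)$ for the spectrum $B_d(X)[1/e]$. For a closed subset $F$, let $\mathbf B^F(X)$ be the fibre of $\mathbf B(X)\to\mathbf B(X\setminus F)$.

**Proposition 5.1.** Let $X\in\mathcal Q$ and let $g:X\to\mathbb P^1$ be a morphism. Let $U,V,W$ be the preimages of $\mathbb P^1\setminus\infty$, $\mathbb P^1\setminus0$ and $\mathbb G_m$. The square of spectra $\mathbf B(O)$, for $O\in\{X,U,V,W\}$, is cartesian.

*Proof.* **Step 1: record an ambient space.** We do this because projective cycles need not glue to a projective cycle. For $T\in\mathrm{Sm}$ and $l\ge0$, let $\Theta^l_O(T)$ classify diagrams
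$$Z\to C_0\to\dots\to C_l$$
over $X\times T$ with the following properties:

- each $C_i$ is projective and quasi-smooth over $X\times T$, of any virtual dimension;
- $Z\in\mathcal Z_{d+\dim T}(O\times T)$;
- $Z\to C_l|_O$ is a closed immersion.

These presheaves are monoids under disjoint union. Their singular constructions, and those of the presheaves below, are grouplike by Lemma 2.1(a).

For fixed $Z$, the diagrams form the nerve of the ∞-category of embeddings $Z\to C|_O$. That category contains an object with $C=\mathbb P^N\times X\times T$ and has binary products, so it is weakly contractible. Thus $|\Theta^\bullet_O(T)|=\mathcal Z(O\times T)$.

Colimits of spectra preserve cartesian squares. It therefore suffices to treat $\mathrm{Sing}\,\Theta_O(k)[1/e]$, where $\Theta=\Theta^l$ for fixed $l$. Gluing gives
$$\Theta_X=\Theta_U\times_{\Theta_W}\Theta_V.$$

**Step 2: pass to extendable cycles.** Let $\Theta'_O\subset\Theta_O$ consist of the objects whose restriction to $W$ is in the essential image of $\Theta_X$.

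For $\theta\in\Theta_O(T)$, put $R_q(\theta)=\mathcal P^0(C_l\times\Delta^q)$. Let $u\theta$ be the base change of the whole diagram along $u\to C_l$. Operators are defined on all of $C_l$, so they preserve extendability. Hence those $u$ with $u\theta\in\Theta'_O$ form an ideal. By Proposition 4.2, it contains an element that is invertible after inverting $e$.

Lemma 3.1 gives a map $\mathrm{Sing}\,\Theta_O\to(\mathrm{Sing}\,\Theta'_O)[1/e]$ whose composites with the inclusion, on either side, are the localization maps. So the inclusion induces an isomorphism on all homotopy groups after inverting $e$. We may replace $\Theta$ by $\Theta'$.

**Step 3: choose an extension.** Let $G^\bullet$ be the Čech nerve of $\Theta_X\to\Theta'_W$, and put $G^r_O=G^r\times_{\Theta_W}\Theta_O$. The map $\Theta_X\to\Theta'_W$ is objectwise surjective on components, so $|G^\bullet_O|=\Theta'_O$. It suffices to treat $G_O=G_O^r$ for fixed $r$.

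An object of $G_O$ consists of a chain $C_\bullet$, cycles $Z^0,\dots,Z^r$ over $X$, and a cycle $Z$ over $O$, all identified over $W$. The restriction $\rho_O:G_X\to G_O$ has a section $\sigma_O$, which extends $Z$ using $Z^0$.

**Step 4: cut and paste.** Given an object of $G_X$, glue $Z^0$ and $Z$ along their common part over $W$. The result $\widetilde Z$ maps to $\widetilde{\mathbb P}$, with $Z^0$ lying over $s_{00}$ and $Z$ over $s_{11}$.

An operator $K\in\mathcal P^0(\mathbb P^1)$ with a lift to $\widetilde{\mathbb P}$ now acts on $G_X$ by
$$(C_\bullet,Z^i,Z)\longmapsto\big(C_\bullet\times_{\mathbb P^1}K,\ Z^i\times_{\mathbb P^1}K,\ \widetilde Z\times_{\widetilde{\mathbb P}}K\big).$$
The last cycle is quasi-smooth and closed in $C_l\times_{\mathbb P^1}K$, since both conditions can be checked locally on $K$. This action is additive in $K$, and families of operators give homotopies.

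Put $H_O=\pi_*\mathrm{Sing}\,G_O(k)$. Lemma 2.5 gives the identity
$$\mathrm{id}+\sigma_W\rho_W=\sigma_U\rho_U+\sigma_V\rho_V$$
on $H_X$. Hence $H_X\to H_U\oplus H_V$ is injective. The sections show that $H_U\to H_W$ is surjective. If $a\in H_U$ and $b\in H_V$ have the same image $c\in H_W$, then $\sigma_Ua+\sigma_Vb-\sigma_Wc$ restricts to both. So
$$0\to H_X\to H_U\oplus H_V\to H_W\to0$$
is exact, and the square is cartesian. ∎

**Proposition 5.2.** The functor $\mathbf B$ satisfies Zariski descent on $\mathcal Q$.

*Proof.* Let $X=U\cup V$ be any open cover. For $O\to X$ in $\mathcal Q$, let $K(O)$ be the total cofibre of the Mayer–Vietoris square of the induced cover of $O$. We must show that $K(X)=0$.

Choose $X\to\mathbb P^N$ such that the preimage of each $\{x_i\ne0\}$ lies in $U$ or in $V$. Choose a good alteration $Y\to\mathbb P^N$ on which every $x_i/x_j$ is a morphism to $\mathbb P^1$. Put $X'=X\times_{\mathbb P^N}Y$. By Lemma 2.4, pullback followed by pushforward along $X'\to X$ is an equivalence on each term of the square. So $K(X)$ is a retract of $K(X')$.

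Apply Proposition 5.1 successively to all the maps $x_i/x_j$. This reduces the vanishing of $K(X')$ to that of $K(O)$, where $O$ lies over an open of $Y$ on which, for each pair $i,j$, one of $x_i/x_j$ and $x_j/x_i$ is regular. On such an open, some $x_i$ divides all the others. Then $O$ lies over $\{x_i\neq0\}$, hence over $U$ or $V$, and $K(O)=0$. ∎

It follows that $\mathbf B$ is invariant under pullback to vector bundles.

**Proposition 5.3.** Let $q:V\to X$ be an étale map in $\mathcal Q$ that is an isomorphism over a reduced closed subscheme $F$. Then $q^*:\mathbf B^F(X)\to\mathbf B^F(V)$ is an equivalence. Thus $\mathbf B$ satisfies Nisnevich descent.

*Proof.* By Proposition 5.2, the assertion is local on $X$ and depends only on a neighbourhood of $F$ in $V$. By the local structure of étale maps, we may assume that $V$ is open in $\bar V=V(P)\subset X\times\mathbb A^1$, with $P(y)$ monic. After translating $y$, we may assume that the lift of $F$ is given by $y=0$. So $P(0)$ vanishes on $F$, and $P'(0)$ is invertible there.

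Zariski excision and finite pushforward define
$$\mathrm{tr}:\mathbf B^F(V)\simeq\mathbf B^F(\bar V)\to\mathbf B^F(X).$$
The diagonal $V\subset\bar V\times_XV$ is open and closed, and contains the pulled-back support. Base change therefore gives $q^*\mathrm{tr}=\mathrm{id}$.

For the other composite, carry out the same construction over $X\times\mathbb A^1$ with the polynomial $P(y)-tP(0)$. This shows that $\mathrm{tr}\,q^*$ is unchanged on homotopy groups if we replace $P$ by $P-P(0)$. Now $y=0$ is a section of $\bar V\to X$, and is an open immersion near $F$. In that case $\mathrm{tr}\,q^*=\mathrm{id}$. ∎

## 6. Localization

**Lemma 6.1.** Let $C\subset\mathbb A^r$ be the zero locus of homogeneous forms of positive degrees, with zero forms allowed. For $F\in\mathcal Q$, the vertex induces an equivalence
$$0_*:\mathbf B(F)\to\mathbf B^{F\times0}(F\times C).$$

*Proof.* We omit the constant factor $F$. Let $\bar C\subset\mathbb P^r$ be defined by the same forms, and let $\iota:C_\infty=V(x_0)\to\bar C$ be the part at infinity.

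The scheme $\bar C\setminus0$ is a line bundle over $C_\infty$. So $\mathbf B^0(C)=\mathbf B^0(\bar C)$ is the fibre of $\iota^*$. The projective completion of this line bundle maps to $\bar C$. Pulling back to it and pushing forward gives a section of $\iota^*$. Also, $0_*:\mathbf B(k)\to\mathbf B(\bar C)$ has the retraction $p_*$. It remains to show that $\iota^*\alpha=0$ implies $\alpha=0_*p_*\alpha$.

Let $W$ be the pullback to $\bar C\times\mathbb A^1$ of the blow-up of $\mathbb P^r\times\mathbb A^1$ along $x_0=t=0$. It is given by $x_0v=tw$ in a $\mathbb P^1$-bundle with coordinates $v,w$. Besides the quasi-smooth projection $W\to\bar C$, homogeneity gives a map
$$\mu=(w:vx_1:\dots:vx_r):W\to\bar C.$$
We regard the fibres of $W$ as correspondences from $\bar C$ to itself.

The fibre at $t=1$ is the identity. The fibre at $t=0$ is $D_1+D_2$. Here $D_1=V(v)\cong\bar C$ is sent to the vertex by $\mu$, and $D_2$ is a $\mathbb P^1$-bundle over $C_\infty$. By Lemma 2.3, $\mathrm{id}-0_*p_*$ is a difference of correspondences that are quasi-smooth over $C_\infty$. Their action factors through $\iota^*$. ∎

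*Proof of Theorem B.* We must show that $\mathbf B(Y)\to\mathbf B^Y(X)$ is an equivalence.

Choose a nowhere dense immersion $X\to\mathbb P^N$. By (I), there is a good alteration $M\to\mathbb P^N$ on which the ideals of the closures of $X_{\rm cl}$ and $Y_{\rm cl}$ become invertible, with strict normal crossing support. By Lemma 2.4, the cofibre for $(X,Y)$ is a retract of the cofibre for their pullbacks to $M$. Replace $X$ and $Y$ by these pullbacks. As in Proposition 4.2, each is now locally of the form
$$V(x_1^{a_1}\cdots x_r^{a_r},0,\dots,0)$$
in $M$, where the $x_i$ are equations of components of the divisor.

Filter $Y$ by the strata of the divisor. It suffices to show that $\mathbf B^F(Y)\to\mathbf B^F(X)$ is an equivalence when $F\subset Y$ is a smooth stratum and the deeper strata have been removed. We show that $\mathbf B(F)$ maps by an equivalence to both.

This is Zariski local on $F$. Locally, $(M,F)$ and $(F\times\mathbb A^r,F\times0)$ have a common Nisnevich neighbourhood that identifies the $x_i$ with the coordinates on $\mathbb A^r$. On it, each of $X$ and $Y$ is identified with the pullback of some $F\times C$ as in Lemma 6.1. That lemma and Proposition 5.3 finish the proof. ∎

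**Corollary 6.2.** For $X\in\mathcal Q$ and any closed subset $F$, we have $B(X\text{ on }F)[1/e]\simeq\mathbf B^F(X)$.

*Proof.* Choose sections $s_1,\dots,s_l$ of line bundles that cut out $F$ as a set. Put $Y_r=V(s_1^r,\dots,s_l^r)\in\mathcal Q$.

Suppose $Z\to X$ lies set-theoretically over $F$, and let $s_i$ be a section of $\mathcal L$. Then the colimit of the spectra $\Gamma(Z,\mathcal L^r)$ under multiplication by $s_i$ is zero. So the space of null-homotopies of $s_i^r$ on $Z$ becomes contractible in the colimit. Hence $B(X\text{ on }F)=\operatorname{colim}_rB(Y_r)$. Apply Theorem B to each $Y_r$. ∎

## 7. Comparison with MGL

On $\mathrm{Sm}$, put
$$\mathbf E^n=(\mathrm{Sing}\,\mathcal P^n)[1/e],\qquad \mathbf M^n=\Omega^\infty\Sigma^{2n,n}\mathrm{MGL}[1/e].$$
By §5, $\mathbf E^n$ is an $\mathbb A^1$-invariant Nisnevich sheaf. By (II), the inclusion $\mathcal F^n\subset\mathcal P^n$ induces
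$$\varphi:\mathbf M^n\to\mathbf E^n\qquad(n\ge1).$$

In both theories, multiplication by the class of $0\in\mathbb P^1$ identifies the $n$-th space with the $\mathbb P^1$-loop space of the next. For $\mathbf E$ this is Lemma 2.2. Thus $\varphi$ extends to all $n\in\mathbb Z$, and it suffices to prove that it is an equivalence for $n\geq1$. It respects products on homotopy groups in all weights, since this can be checked after multiplying by point classes.

**Injectivity.** Let $a\in\pi_i\mathbf M^n(X)$ satisfy $\varphi(a)=0$. By Proposition 3.2, the map
$$\mathbf M^n=L_{\rm mot}\mathcal F^n_0[1/e]\to L_{\rm mot}\mathcal F^n_\infty[1/e]$$
factors through $\varphi$. Filtered colimits of motivic spaces are computed objectwise, so $a$ dies in $L_{\rm mot}\mathcal F^n_N[1/e]$ for some finite $N$.

That space maps to $\mathbf M^{n+N}(\mathbb P^N\times-)$, where the image of $a$ is its product with the class $h^N$ of a point. The projective bundle formula for $\mathrm{MGL}$ gives $a=0$.

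**Surjectivity.** By Proposition 3.2, every element of $\pi_i\mathbf E^n(X)$ has the form $p_*\varphi(a)$ for some $a\in\pi_i\mathbf M^{n+N}(\mathbb P^N\times X)$. Write $a=\sum a_jh^j$. Then
$$p_*\varphi(a)=\sum_j\varphi(a_j)[\mathbb P^{N-j}].\tag{3}$$
It suffices to show that each $[\mathbb P^r]$ is in the image of $\varphi$.

For $r\ge1$, the diagonal of $\mathbb P^r\times\mathbb P^r$ is a finite cycle. Write its class in $\mathrm{MGL}$ as $\sum c_{ij}h_1^ih_2^j$. Restriction to the two factors shows that $c_{0j}=\delta_{jr}$ and $c_{i0}=\delta_{ir}$. Applying $\varphi$ and pushing forward to $\operatorname{Spec}k$ gives
$$[\mathbb P^r]=-\sum_{i,j\ge1}\varphi(c_{ij})[\mathbb P^{r-i}][\mathbb P^{r-j}].\tag{4}$$
Induction on $r$ finishes the argument.

So $\varphi$ is an equivalence. With Corollary 6.2 this proves Theorem A(1). Embedding $X\in\mathcal Q$ in a smooth scheme and applying Theorem B proves A(2).

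**Pushforwards.** Consider a closed immersion of smooth schemes. In both theories, deformation to the normal bundle identifies its pushforward with multiplication by the class of the zero section. By (II), $\varphi$ therefore commutes with this pushforward, also with supports.

In particular, the class used in (4) is the usual $\mathrm{MGL}$-class of the diagonal. The $\mathrm{MGL}$-classes of projective spaces then satisfy the same recursion, so $\varphi$ sends them to the classes $[\mathbb P^r]$. By (3), which also holds with supports, $\varphi$ commutes with pushforward along $\mathbb P^N\times X\to X$. Hence it commutes with all projective pushforwards. Since $\varphi(1)=1$, it preserves fundamental classes.

## 8. Arbitrary singularities

*Proof of Theorem A(3).* We adapt the induction in [L, §6]. Put
$$b(X)=\pi_0B_*(X)[1/e],\qquad H(X)=\mathrm{MGL}'_{2*,*}(X)[1/e].$$
For $X$ closed in a smooth $M$, the map $B(X)\to B(M\text{ on }X)$ induces $\vartheta:b(X)\to H(X)$. By §7 it commutes with projective pushforward and is bijective for $X\in\mathcal Q$. By (III), it is a map of modules over $\Lambda=\mathbb L[1/e]$.

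For each integral closed $V\subset X$, choose a good alteration $Y_V\to V$. At the generic point of $V$, its class is its degree, a unit of $\Lambda$. By (III), localization for $\mathrm{MGL}'$ and noetherian induction, the classes $[Y_V]$ generate $H(X)$. So $\vartheta$ is surjective.

*The classes $[Y_V]$ also generate $b(X)$.* Since $b(Z)=H(Z)$ for $Z\in\mathcal Q$, the module $b(X)$ is generated by smooth connected $Y\to X$. We induct on $\dim Y$.

Let $V$ be the image of $Y$. Take good alterations $Y_j$ of the irreducible components of $(Y\times_VY_V)_{\rm cl}$ that dominate $Y$. Their degrees over $Y$ generate the unit ideal of $\mathbb Z[1/e]$. In $b(Y)=H(Y)$, the class $[Y]$ is therefore a combination of the $[Y_j]$ and of smooth varieties of dimension less than $\dim Y$. In $b(Y_V)=H(Y_V)$, each $[Y_j]$ is a combination of $[Y_V]$ and of smooth varieties of dimension less than $\dim V$. This proves the claim.

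*Injectivity.* By the claim we may assume $X$ is classical and reduced, and we use noetherian induction. Let $\vartheta(\alpha)=0$, and let $V$ be an irreducible component of $X$. Restriction to its generic point shows that the coefficient of $[Y_V]$ in $\alpha$ is zero. So $\alpha$ comes from some $\beta\in b(W)$, where $W\subsetneq X$ is closed and contains all the other components. Then $\vartheta(\beta)=\partial\xi$ for some $\xi\in\mathrm{MGL}'_{2*+1,*}(X\setminus W)[1/e]$.

Enlarge $W$ so that $X\setminus W$ is smooth and the class of $\pi:Y_V\to V$ restricts there to its degree. By the projection formula, $\xi=\pi_*\xi'$ for some $\xi'$. By surjectivity, choose $\gamma\in b(\pi^{-1}W)$ with $\vartheta(\gamma)=\partial\xi'$. By induction, $\pi_*\gamma=\beta$. But $\gamma$ maps to zero in $b(Y_V)=H(Y_V)$. Hence $\alpha=0$. ∎

*Proof of Corollary C.* (1) The groups $\Omega_*(X)[1/e]$ and $b(X)$ have the same generators. The relations of $b(X)$ hold in $\Omega_*(X)[1/e]$ by Annala's homotopy invariance theorem. Conversely, there are two kinds of defining relations in [A, §2.3].

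The derived double point relations hold in $b(X)$ by Lemma 2.3.

A decomposition relation concerns a map from $Z\in\mathcal Q$ to the stack $\{ab=0\}\subset[\mathbb A^1/\mathbb G_m]^2$, such that the pullbacks of the two branches lie in $\mathcal Q$. Such a map is quasi-smooth, as can be checked after restriction to the two smooth branches. It lifts to a quasi-smooth map $Z\to D$, where $D=D_1+D_2\subset W$ is the universal divisor in the proof of Lemma 2.3.

The relation is the pullback of the formal group law identity for $[D]$ in $b(D)\cong\mathrm{MGL}^{2*,*}_D(W)[1/e]$. By (II), the classes of these divisors are first Chern classes with supports. These come from pointed maps $W/(W\setminus D)\to B\mathbb G_m$, so they satisfy the formal group law (compare [L, §5]). Thus $\Omega_*(X)[1/e]=b(X)$, and Theorem A(3) and (III) give the assertions.

(2) By definition, $\pi_0B_d(k)$ is the set of projective quasi-smooth derived schemes of virtual dimension $d$, modulo chains of families over $\mathbb A^1$. In characteristic zero, Theorem A identifies this set with $\mathrm{MGL}_{2d,d}(k)=\mathbb L_d$, preserving fundamental classes. Elements of $\mathbb L_d$ are determined by their Chern numbers [LM]. ∎

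## References

[A] T. Annala, *Algebraic Spivak's theorem and applications*, Geom. Topol. 27 (2023); arXiv:2101.04162.

[AY] T. Annala, S. Yokura, *Bivariant algebraic cobordism with bundles*, Algebr. Geom. 10 (2023).

[BH] T. Bachmann, M. J. Hopkins, *Motivic Eilenberg–Mac Lane spaces at the characteristic*, arXiv:2611.02320.

[D] F. Déglise, *Bivariant theories in motivic stable homotopy*, Doc. Math. 23 (2018).

[EHKSY] E. Elmanto, M. Hoyois, A. A. Khan, V. Sosnilo, M. Yakerson, *Modules over algebraic cobordism*, Forum Math. Pi 8 (2020); arXiv:1908.02162.

[H] M. Hoyois, *From algebraic cobordism to motivic cohomology*, J. reine angew. Math. 702 (2015).

[HJNTY] M. Hoyois, J. Jelisiejew, D. Nardin, B. Totaro, M. Yakerson, *The Hilbert scheme of infinite affine space and algebraic K-theory*, arXiv:2002.11439.

[HKR] J. Hekking, A. A. Khan, D. Rydh, *Deformation to the normal bundle and blow-ups via derived Weil restrictions*, preprint.

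[L] M. Levine, *Comparison of cobordism theories*, J. Algebra 322 (2009); arXiv:0807.2238.

[LD] M. Levine, B. Drew, *Future directions and discussion*, notes from the Talbot Workshop, 2014.

[LM] M. Levine, F. Morel, *Algebraic Cobordism*, Springer, 2007.

[LP] M. Levine, R. Pandharipande, *Algebraic cobordism revisited*, Invent. Math. 176 (2009).

[LS] P. Lowrey, T. Schürg, *Derived algebraic cobordism*, J. Inst. Math. Jussieu 15 (2016); arXiv:1211.7023.

[St] *The Stacks Project*.

[T] M. Temkin, *Tame distillation and desingularization by p-alterations*, Ann. of Math. 186 (2017); arXiv:1508.06255.
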